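\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{clai}[prop]{Claim}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Quasiconformal Jacobian problem for Sobolev weights and logarithmic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every dimension $n\ge2$, the weight $e^{nu}$ is the Jacobian of a quasiconformal mapping of $\R^n$ if the gradient of $u$ belongs to $L^n$, or if $u$ is the logarithmic potential of a finite signed measure whose positive part has mass less than one.
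\end{abstract}

\tableofcontents

\section{Introduction}

Throughout the paper $n\ge2$. A homeomorphism $f$ of $\R^n$ of class $W^{1,n}_{loc}$ is \emph{$K$-quasiconformal} if
$$
\|Df\|^n\le K\cdot J_f
$$
almost everywhere, where $J_f=\det Df$.

By a \emph{weight} we mean a locally integrable function which is positive almost everywhere. A weight is a \emph{$K$-quasiconformal Jacobian} if it equals $J_f$ almost everywhere for some $K$-quasiconformal $f$. Two weights are \emph{comparable} if their ratio lies between two positive constants.

The \emph{logarithmic potential} of a finite signed measure $\nu=\nu^+-\nu^-$ on $\R^n$ is the function
$$
u(x)=\int\log\frac{1+|y|}{|x-y|}\,d\nu(y).
$$

\begin{theo}\label{sobolev}
For any $E$ there exists $K=K(n,E)$ such that $e^{nu}$ is a $K$-quasiconformal Jacobian for every $u\in W^{1,n}_{loc}(\R^n)$ with $\int|\nabla u|^n\le E$.
\end{theo}

\begin{theo}\label{potential}
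For any $E$ and any $b<1$ there exists $K=K(n,b,E)$ such that $e^{nu}$ is a $K$-quasiconformal Jacobian whenever $u$ is the logarithmic potential of a measure $\nu$ with $\nu^+(\R^n)\le b$ and $|\nu|(\R^n)\le E$.
\end{theo}

The bound $b<1$ is optimal: a unit point mass gives $e^{nu}=|x|^{-n}$, which is not locally integrable.

These theorems belong to the quasiconformal Jacobian problem of G.\,David and S.\,Semmes~\cite{DS}, which asks what weights are comparable to quasiconformal Jacobians. One reason for interest in this problem comes from conformal geometry. A smooth metric $g=e^{2u}|dx|^2$ on $\R^n$ with integrable $Q$-curvature is called \emph{normal} if $u$ is, up to a constant, the logarithmic potential of $c_n^{-1}Q_g\,d\mathrm{vol}_g$. Here $c_n$ is the total $Q$-curvature of a round hemisphere.

\begin{coro}\label{metrics}
Let $u$ be a continuous function as in Theorem~\ref{sobolev} or~\ref{potential}. Then $(\R^n,e^{2u}|dx|^2)$ is $K$-biLipschitz equivalent to Euclidean space. In particular, a normal metric with $\int Q_g^+\,d\mathrm{vol}_g<c_n$ is biLipschitz equivalent to the Euclidean one, with a constant depending only on $n$, $\int Q_g^+\,d\mathrm{vol}_g$ and $\int Q_g^-\,d\mathrm{vol}_g$.
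\end{coro}

David and Semmes showed that quasiconformal Jacobians are so-called strong $A_\infty$ weights. This necessary condition is not sufficient~\cite{Se,La,Bi}. In the plane, Theorem~\ref{potential} with comparability in place of equality follows from the theorem of M.\,Bonk and U.\,Lang on surfaces of bounded integral curvature~\cite{BL}. M.\,Bonk, J.\,Heinonen and E.\,Saksman~\cite{BHS1} obtained the corresponding planar form of Theorem~\ref{sobolev}; for $n\ge3$ they got the strong $A_\infty$ property. In~\cite{BHS2} they proved comparability in all dimensions for potentials of measures whose total variation is below a small dimensional constant. Y.\,Wang~\cite{W1} reached the constant $c_n$ for smooth normal metrics, with bounds that depend on the metric. In~\cite{W2} she proved the strong $A_\infty$ property with uniform bounds. As far as we know, Theorems~\ref{sobolev} and~\ref{potential} were open for $n\ge3$ even with comparability in place of equality.

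Equality is a much stronger conclusion, also in the plane. A quasiconformal mapping with Jacobian comparable to $1$ is biLipschitz, and D.\,Burago and B.\,Kleiner~\cite{BK} found continuous functions arbitrarily close to $1$ which are not Jacobians of biLipschitz mappings (see also~\cite{Mc}).

Our starting point is the way in which M.\,Prasolov~\cite{Pr} avoids this obstruction in his area-preserving Schoenflies theorem. He first takes a mapping whose Jacobian is wrong by a factor that is tame on each cell of a Whitney tiling. He then removes this factor, although it may oscillate on infinitely many scales, by giving every cell the required area and correcting the Jacobian inside the cells. We need the following form of his second step.

For an open set $\Omega\ne\R^n$ put $\delta(x)=\dist(x,\R^n\setminus\Omega)$. We call a function $u$ \emph{$(\gamma,\Lambda)$-regular in $\Omega$}, where $0<\gamma<1$, if
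$$
|u(x)-u(y)|\le\Lambda\left(\frac{|x-y|}{\delta(x)}\right)^{\gamma}
\quad\text{for }x\in\Omega,\ |x-y|\le\frac{\delta(x)}2 .
$$
A bounded domain $\Omega$ is a \emph{$c$-John domain} if there is $x_*\in\Omega$ such that every point of $\Omega$ is the initial point of a path $\Gamma$ in $\Omega$, parametrized by arc length, which ends at $x_*$ and satisfies $\delta(\Gamma(s))\ge cs$. Bounded Lipschitz domains are John domains.

\begin{prop}\label{whitney}
Let $\Omega$ be a $c$-John domain. Let $u$ be $(\gamma,\Lambda)$-regular in $\Omega$, with $|u|\le\Lambda$ and $\int_\Omega e^u=|\Omega|$. Then there is an $L$-biLipschitz homeomorphism of $\R^n$ which is the identity outside $\Omega$ and has Jacobian $e^u$ in $\Omega$. The constant $L$ depends only on $n,c,\gamma,\Lambda$.
\end{prop}

The model for this statement is~\cite[Proposition 1.3]{Pr}, which concerns functions constant on the cells of a Whitney tiling of a square. We replace the piecewise linear construction given there by Moser's flow~\cite{Mo}, moving mass along John paths as in~\cite{ADM}.

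Proposition~\ref{whitney} alone does not suffice, because the singularities of a Sobolev function can be dense. So we also need a counterpart of the first step. We construct a quasiconformal mapping which produces all the small singularities exactly and leaves a factor that is regular outside a finite set. This mapping is a composition of many small deformations, as in~\cite{Re,BHS2}. The deformations come from our main lemma, a solution of the divergence equation with bounded trace-free part of the gradient. The lemma is related to the endpoint estimates of J.\,Bourgain and H.\,Brezis~\cite{BB1,BB2} and J.\,Van Schaftingen~\cite{VS}. From Bourgain and Brezis we borrow the device of solving approximately and iterating.

The same argument gives two more results. The first concerns the boundary value problem, which is classically solved for H\"older, Dini and supercritical Sobolev data~\cite{DM,RY,Ye}. Our data may be discontinuous on a dense set.

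\begin{theo}\label{dirichlet}
Let $\Omega$ be a John domain. Let $\rho\in W^{1,n}(\Omega)$ lie between two positive constants, and let $\int_\Omega\rho=|\Omega|$. Then there is a biLipschitz homeomorphism of $\R^n$ which is the identity outside $\Omega$ and has Jacobian $\rho$ in $\Omega$.
\end{theo}

\begin{theo}\label{morrey}
For any $p\in(n-1,n]$ there exists $\varepsilon_0=\varepsilon_0(n,p)>0$ with the following property. If $u\in W^{1,p}_{loc}(\R^n)$ and $\int_B|\nabla u|^p\le\varepsilon_0^p\,r^{n-p}$ for every ball $B$, where $r$ is the radius of $B$, then $e^{nu}$ is a $2$-quasiconformal Jacobian.
\end{theo}

Under this hypothesis the strong $A_\infty$ property was proved by \c S.\,Costea~\cite{Co}. For $n\ge3$ the range of $p$ is optimal. Write $x=(x',x_n)$, and put $u=-\varepsilon\log\log(1/|x'|)$ for $|x'|<1/e$ and $u=0$ elsewhere. The gradient of this function of $x'$ belongs to $L^{n-1}(\R^{n-1})$. So for small $\varepsilon$ the hypothesis holds with $p=n-1$ and any given $\varepsilon_0$. But a quasiconformal $f$ with $J_f\le Ce^{nu}$ would be Lipschitz, with $\|Df\|$ tending to zero uniformly near the axis $x'=0$. It would be constant on this axis, which is impossible.

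\subsection{General plan of the proofs}

In Section~\ref{auxiliary} we prove Proposition~\ref{whitney}. We deduce Lemma~\ref{finite}: a doubling weight whose logarithm is regular outside a finite set is a quasiconformal Jacobian.

In Section~\ref{sparse-section} we introduce sparse sums of H\"older bumps and realize small sparse sums as logarithms of Jacobians. The linear statement on which this rests is Lemma~\ref{main-lemma}; its proof is postponed to Section~\ref{main-section} and uses no other result of the paper. In Section~\ref{merging-section} we cut a function into dyadic pieces and merge these into a sparse sum, which yields Theorem~\ref{morrey}. In Section~\ref{large-section} we show that the large pieces gather around finitely many points, and Lemma~\ref{finite} then gives Theorems~\ref{sobolev} and~\ref{potential}. Theorem~\ref{dirichlet} is proved in Section~\ref{boundary-section} and Corollary~\ref{metrics} in Section~\ref{metric-section}.

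\section{Some auxiliary mappings with prescribed Jacobian}
\label{auxiliary}

Balls are open. We write $r(B)$ for the radius of $B$, $\lambda B$ for the concentric ball of radius $\lambda r(B)$, and $u_B$ for the mean value of $u$ over $B$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ depends only on $n$ and the parameters of the statement being proved. We write $X\approx Y$ if $X\lesssim Y\lesssim X$. A measure $\mu$ is \emph{$\Lambda$-doubling} if $0<\mu(2B)\le\Lambda\mu(B)<\infty$ for all balls $B$.

Fix a smooth function $\varphi\ge0$ with integral $1$, supported in the unit ball. Put $\psi(x)=x\varphi(x)$, $\varphi_t(x)=t^{-n}\varphi(x/t)$ and $\psi_t(x)=t^{-n}\psi(x/t)$. Then
\begin{equation}\label{heat}
\partial_t\varphi_t=-\dv\psi_t .
\end{equation}

For a scalar or matrix function $g$ on $\R^n$ which vanishes outside a ball $B$ let
$$
\|g\|_B=\|g\|_{B,\gamma}=r(B)^\gamma\sup_{x\ne y}\frac{|g(x)-g(y)|}{|x-y|^\gamma}.
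$$
Then $|g|\le\|g\|_B$ and $|g*\varphi_t-g|\le\|g\|_B\,(t/r(B))^\gamma$. Derivatives of $\varphi$ and $\psi$ have zero integral, so for $j\ge1$
\begin{equation}\label{mollify}
|\nabla^j(g*\varphi_t)|+|\nabla^j(g*\psi_t)|\lesssim\|g\|_B\,r(B)^{-\gamma}\,t^{\gamma-j}.
\end{equation}

For $0<\kappa\le1/100$, any open set $\Omega\ne\R^n$ has a \emph{Whitney cover with parameter $\kappa$}. This is a countable family of balls $D_S=B(x_S,r_S)$ with $r_S=\kappa\delta(x_S)$, together with a smooth partition of unity $\theta_S$ on $\Omega$. The function $\theta_S$ is supported in $D_S$, and $|\nabla\theta_S|\lesssim1/r_S$. The overlap of the balls $B(x_S,\delta(x_S)/2)$ is bounded in terms of $n$ and $\kappa$.

We use the following standard facts~\cite{Va,AVV}. Dilatations $K$ multiply under composition, inverses of quasiconformal mappings are quasiconformal, and the chain rule and the change of variables formula hold. If $f$ is $K$-quasiconformal and $F$ is $f$ or $f^{-1}$, then
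\begin{equation}\label{qs}
\frac{|F(x)-F(y)|}{|F(x)-F(z)|}\le C(n,K)\max\left(t^{1/K},t^K\right),\qquad t=\frac{|x-y|}{|x-z|}.
\end{equation}
A homeomorphism which is a locally uniform limit of $K$-quasiconformal mappings is $K$-quasiconformal. By Gehring's theorem~\cite{Ge} there are $s>1$ and $C$, depending on $n$ and $K$, such that $(J_f^s)_B\le C\,((J_f)_B)^s$ for all balls $B$.

\begin{lemm}\label{transfer}
Let $f$ be $K$-quasiconformal. If $u$ is $(\gamma,\Lambda)$-regular in $\Omega$, then $u\circ f^{-1}$ is $(\gamma/K,C\Lambda)$-regular in $f(\Omega)$, with $C=C(n,K)$. If $\mu$ is $\Lambda$-doubling, then $f_*\mu$ is doubling with a constant depending only on $n,K,\Lambda$.
\end{lemm}

\begin{proof}
Let $\delta'$ be the distance to the complement of $f(\Omega)$. Let $x\in\Omega$, and let $z$ be a nearest point of $\R^n\setminus\Omega$. Apply~(\ref{qs}) to $f^{-1}$ and the points $f(x),f(y),f(z)$. If $t=|f(x)-f(y)|/\delta'(f(x))\le1$, we get $|x-y|/\delta(x)\le Ct^{1/K}$. This gives the required inequality when $t$ is below a small constant. For the remaining $t\le1/2$ we cut the segment $[f(x),f(y)]$ into a bounded number of parts.

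By~(\ref{qs}), for each ball $B'$ there is a ball $B\subset f^{-1}(B')$ with $f^{-1}(2B')\subset CB$. This proves the second statement.
\end{proof}

\begin{lemm}\label{limit}
Let $f_m$ be $K$-quasiconformal, and let $f_m(x_0)$ be bounded for some $x_0$. Suppose that $J_{f_m}\to\omega$ and $0<\omega<\infty$ almost everywhere. Then a subsequence of $f_m$ converges locally uniformly to a $K$-quasiconformal $f$ with $J_f=\omega$.
\end{lemm}

\begin{proof}
Fix a ball $B$. The functions $J_{f_m}/(J_{f_m})_B$ have mean $1$ and are bounded in $L^s(B)$, so no subsequence of them tends to $0$ almost everywhere. Hence $(J_{f_m})_B$ is bounded. Then $J_{f_m}$ is bounded in $L^s(B)$ and converges to $\omega$ in $L^1(B)$. In particular $|f_m(B)|$ has a finite positive limit. By~(\ref{qs}), along a subsequence $f_m$ and $f_m^{-1}$ converge locally uniformly to a homeomorphism $f$ and its inverse. For a continuous $\phi$ with compact support we pass to the limit in $\int\phi J_{f_m}=\int\phi\circ f_m^{-1}$ and get $\int\phi\,\omega=\int\phi J_f$.
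\end{proof}

\begin{proof}[Proof of Proposition~\ref{whitney}]
Put $\rho=e^u$. Take a Whitney cover with $\kappa=1/100$ and let $g_S=\theta_S\cdot(\rho-1)$. Then $\|g_S\|_{D_S}\lesssim1$ and $\sum_S\int g_S=0$. We deform $\rho$ to $1$ through densities that satisfy a continuity equation with a Lipschitz velocity.

\smallskip\noindent{\bf Step 1.} We smooth the density within each cell. For $0<t\le1$ let
$$
\rho_t=1+\sum_Sg_S*\varphi_{tr_S},\qquad w_t=\sum_Sr_S\cdot g_S*\psi_{tr_S}.
$$
By~(\ref{heat}), $\partial_t\rho_t+\dv w_t=0$. Since $|\rho_t-\rho|\lesssim t^\gamma$, we can fix $t_0\approx1$ such that $\rho_t\approx1$ for $t\le t_0$. We have $|w_t|\lesssim\delta$, and~(\ref{mollify}) gives $|\nabla w_t|\lesssim t^{\gamma-1}$ and $|\nabla\rho_t|\lesssim t^{\gamma-1}/\delta$. So the field $w_t/\rho_t$, extended by zero outside $\Omega$, is $Ct^{\gamma-1}$-Lipschitz.

\smallskip\noindent{\bf Step 2.} We exchange mass between the cells. Let $(p(s),r(s))$, $0\le s\le s_1$, be a Lipschitz path of centers and radii, and put $b_s=\varphi_{r(s)}(\cdot-p(s))$. By~(\ref{heat}), $b_0-b_{s_1}$ is the divergence of the field
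\begin{equation}\label{flux}
x\mapsto\int_0^{s_1}b_s(x)\left(p'(s)+r'(s)\frac{x-p(s)}{r(s)}\right)ds .
\end{equation}
For $y\in D_S$ consider the following path. It goes linearly from $(y,t_0r_S)$ to $(x_S,r_S)$ in time $r_S$. It continues as $(\Gamma(s),\delta(\Gamma(s))/100)$, where $\Gamma$ is a fixed John path from $x_S$ to $x_*$. Let $W_{S,y}$ be the corresponding field~(\ref{flux}), and let
$$
w=\sum_S\int g_S(y)\,W_{S,y}\,dy .
$$

We estimate $w$ at a point $z\in\Omega$. A bump $b_s$ contributes near $z$ only if $\delta(p(s))\approx r(s)\approx\delta(z)$. By the John condition this can happen only during an initial time interval of length $\lesssim\delta(z)$. Hence it can happen only if $D_S\subset B(z,C\delta(z))$, and the sum of $\int|g_S|$ over these $S$ is $\lesssim\delta(z)^n$. The derivatives of order $j$ of the integrand in~(\ref{flux}) are $O(\delta(z)^{-n-j})$. Thus $w$ is smooth in $\Omega$, with $|w|\lesssim\delta$ and $|\nabla w|\lesssim1$.

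All the paths end with the same bump, and $\sum_S\int g_S=0$. Therefore $\dv w=\rho_{t_0}-1$. The densities $\rho^\tau=(1-\tau)\rho_{t_0}+\tau$, $0\le\tau\le1$, satisfy $\partial_\tau\rho^\tau+\dv w=0$. The fields $w/\rho^\tau$, extended by zero, are $C$-Lipschitz.

\smallskip\noindent{\bf Step 3.} Follow the flow of $w_t/\rho_t$ from a time $t_1>0$ to $t_0$, and then the flow of $w/\rho^\tau$ from $0$ to $1$. The resulting homeomorphism is the identity outside $\Omega$. It is $L$-biLipschitz with $L$ independent of $t_1$, because $t^{\gamma-1}$ is integrable at $0$. By Liouville's formula its Jacobian in $\Omega$ is $\rho_{t_1}$. We let $t_1\to0$ and apply Lemma~\ref{limit}.
\end{proof}

\begin{lemm}\label{finite}
Let $Z\subset\R^n$ consist of $N\ge1$ points. Let $u$ be $(\gamma,\Lambda)$-regular in $\R^n\setminus Z$, and let $\mu=e^udx$ be $\Lambda$-doubling. Then $e^u$ is a $K$-quasiconformal Jacobian with $K=K(n,N,\gamma,\Lambda)$.
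\end{lemm}

\begin{proof}
{\bf Step 1.} Let $Z=\{0\}$. We tile $\R^n\setminus\{0\}$ by the annuli $A_k=\{2^k<|x|<2^{k+1}\}$, $k\in\mathbb Z$, and first give each of them the right volume. Define $R_k$ by $|B(0,R_k)|=\mu(B(0,2^k))$. By doubling, $\mu(A_k)\approx\mu(B(0,2^k))$, so $1+c\le R_{k+1}/R_k\le C$ with $c>0$.

Let $F$ be the radial homeomorphism such that $|F(x)|=R_k$ for $|x|=2^k$, and $|F(x)|^n$ is an affine function of $|x|^n$ on each $A_k$. On $A_k$ we have $J_F=\mu(A_k)/|A_k|\approx(R_k/2^k)^n$, and the tangential stretch is $\approx R_k/2^k$. Hence the radial stretch is also $\approx R_k/2^k$, and $F$ is quasiconformal with a controlled constant.

The annuli are John domains with a common constant, and the oscillation of $u$ on $A_k$ is $\lesssim1$. Proposition~\ref{whitney} gives uniformly biLipschitz mappings of the annuli, equal to the identity on their boundaries, with Jacobians $e^u|A_k|/\mu(A_k)$. Together they form a biLipschitz homeomorphism $\Phi$ of $\R^n$, and $J_{F\circ\Phi}=e^u$.

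\smallskip\noindent{\bf Step 2.} Let $N\ge2$; we use induction on $N$. Take $z\in Z$, and put $d=\dist(z,Z\setminus\{z\})$ and $B_0=B(z,d/2)$. Let $c$ be the value of $u$ at some point of $\partial B_0$. Then $|u-c|\lesssim1$ on $B_0\setminus\frac14B_0$. Take a cut-off function $0\le\vartheta\le1$ supported in $B_0$, equal to $1$ on $\frac12B_0$, with $|\nabla\vartheta|\lesssim1/d$. Let
$$
u''=\vartheta\cdot(u-c),\qquad u'=u-u''.
$$
The function $u''$ is regular in $\R^n\setminus\{z\}$ with controlled constants. The function $u'$ is constant on $\frac12B_0$, and outside $\frac14B_0$ the distances to $Z$ and to $Z\setminus\{z\}$ are comparable. So $u'$ is regular outside $Z\setminus\{z\}$, also with controlled constants.

We check that $\mu'=e^{u'}dx$ is doubling. We have $e^{u'}\approx e^u$ outside $\frac12B_0$ and $e^{u'}\approx e^c$ on $B_0$. If $r(B)\le d/16$, then $2B$ lies in one of these two regions, so $\mu'(2B)\lesssim\mu'(B)$. If $r(B)>d/16$, we claim that $\mu'(B)\approx\mu(B)$. This is clear when $B$ misses $\frac12B_0$. Otherwise $B\cap B_0$ contains a ball of radius $\approx d$, so both $\mu(B\cap B_0)$ and $\mu'(B\cap B_0)$ are $\approx e^cd^n$. Thus $\mu'$ is doubling.

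By induction $e^{u'}=J_{f'}$ for a quasiconformal $f'$. The measure with density $\exp(u''\circ f'^{-1})$ is $f'_*\mu$. By Lemma~\ref{transfer} and Step~1, this density is the Jacobian of a quasiconformal $f''$. The mapping $f''\circ f'$ has Jacobian $e^u$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Sparse sums}
\label{sparse-section}

\begin{defi}
Let $0<\beta\le1$ and $0<\gamma<1$. A \emph{$(\beta,\gamma)$-sparse sum of size $a$} is a finite sum $u=\sum g_i$, given together with balls $B_i$, such that $g_i$ vanishes outside $B_i$ and
$$
\sum_{i:\,B_i\subset B}\|g_i\|_{B_i,\gamma}\;r(B_i)^\beta\le a\cdot r(B)^\beta
$$
for every ball $B$. The sum is \emph{located in} a ball $D$ if all the $B_i$ lie in $D$.
\end{defi}

Sparse sums of size $1$ are not uniformly bounded: consider bumps of height comparable to $1$ on the balls $B(0,2^{-i})$.

\begin{lemm}\label{invariance}
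There is $M=M(n)$ with the following property. Let $f$ be $K$-quasiconformal with $K\le\min(2,1/\beta)$. Let $u$ be a $(\beta,\gamma)$-sparse sum of size $a$ located in $D=B(x,r)$. Put $D'=B(f(x),2\diam f(D))$. Then $5D'\subset f(MD)$, and $u\circ f^{-1}$ is a $(1,\gamma/2)$-sparse sum of size $Ca$ located in $D'$, with $C=C(n)$.
\end{lemm}

\begin{proof}
The inclusion follows from~(\ref{qs}). Let $x_i$ be the center of $B_i$ and $B_i'=B(f(x_i),\diam f(B_i))$. Then $f(B_i)\subset B_i'\subset D'$. By~(\ref{qs}), for $y,y'$ in the closure of $B_i'$,
$$
|f^{-1}(y)-f^{-1}(y')|\lesssim r(B_i)\left(|y-y'|/r(B_i')\right)^{1/2}.
$$
Hence $\|g_i\circ f^{-1}\|_{B_i',\gamma/2}\lesssim\|g_i\|_{B_i,\gamma}$.

Given a ball $B'$, choose a ball $B\supset f^{-1}(B')$ with $\diam f(B)\lesssim r(B')$; this is possible by~(\ref{qs}). If $B_i'\subset B'$, then $B_i\subset B$ and
$$
\frac{r(B_i')}{r(B')}\lesssim\left(\frac{r(B_i)}{r(B)}\right)^{1/K}\le\left(\frac{r(B_i)}{r(B)}\right)^{\beta}.
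$$
We multiply by $\|g_i\|_{B_i}$ and sum.
\end{proof}

\begin{prop}\label{small}
For any $\beta,\gamma\in(0,1)$ and $A\ge1$ there exists $\varepsilon=\varepsilon(n,\beta,\gamma,A)>0$ with the following property. Let $D_S$ be finitely many balls such that no point lies in more than $A$ of the balls $MD_S$. Let $u^S$ be $(\beta,\gamma)$-sparse sums of size $\varepsilon$ located in $D_S$. Then there is a $2$-quasiconformal $f$, equal to the identity outside $\bigcup MD_S$, such that
$$
\log J_f=\sum_S\left(u^S-\sigma^S\right),
$$
where $\sigma^S$ vanishes outside $MD_S$ and $\|\sigma^S\|_{MD_S,1/2}\le1$.
\end{prop}

\begin{proof}
Put $K_0=\min(2,1/\beta)$ and $u=\sum u^S$. The function $u$ is bounded. Fix a large integer $N$. We construct biLipschitz $K_0$-quasiconformal mappings $f_0=\mathrm{id},f_1,\dots,f_N$, equal to the identity outside $\bigcup MD_S$.

Suppose that $f_k$ is constructed. Apply Lemma~\ref{invariance} to $f_k$ and $u^S$, and let $D_S'$ be the ball it provides. Then apply Lemma~\ref{main-lemma} to $u^S\circ f_k^{-1}$. We get a Lipschitz field $v_k^S$ and a function $\sigma_k^S$, both vanishing outside $5D_S'\subset f_k(MD_S)$, such that
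$$
\dv v_k^S=u^S\circ f_k^{-1}-\sigma^S_k,\qquad|\sigma_k^S|+r(D_S')\,|\nabla\sigma_k^S|\lesssim\varepsilon ,
$$
and the trace-free part of $Dv_k^S$ is $O(\varepsilon)$. Let $v_k=\sum_Sv_k^S$. By the bounded overlap,
$$
Dv_k=\tfrac1n(\dv v_k)I+O(\varepsilon).
$$
In particular, $v_k$ is $H$-Lipschitz, where $H$ depends on $\sup|u|$ but not on $k$ or $N$.

Put $f_{k+1}=(\mathrm{id}+v_k/N)\circ f_k$. For $N$ large in terms of $H$, the mapping $\mathrm{id}+v_k/N$ is a biLipschitz homeomorphism. Its differential differs by $O(\varepsilon/N)$ from a multiple of $I$ that is close to $I$. So it is $\exp(C\varepsilon/N)$-quasiconformal, with $C$ independent of $H$. Hence $f_{k+1}$ is $\exp(C\varepsilon(k+1)/N)$-quasiconformal. If $e^{C\varepsilon}\le K_0$, the construction continues up to $f_N$.

The logarithm of the Jacobian of $\mathrm{id}+v_k/N$ is $\dv v_k/N+O(H^2/N^2)$. By the chain rule,
$$
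\log J_{f_N}=\sum_S\left(u^S-\frac1N\sum_{k<N}\sigma_k^S\circ f_k\right)+O(H^2/N).
$$
Each function $\sigma_k^S\circ f_k$ vanishes outside $MD_S$. By~(\ref{qs}), $\|\sigma_k^S\circ f_k\|_{MD_S,1/2}\le C\varepsilon$, and we may assume that $C\varepsilon\le1$. By the Arzel\`a--Ascoli theorem, the averages over $k$ converge uniformly to some functions $\sigma^S$ along a sequence $N\to\infty$. Lemma~\ref{limit} completes the proof.
\end{proof}

\begin{coro}\label{small-global}
Let $u_m$ be $(\beta,\gamma)$-sparse sums of size $\varepsilon(n,\beta,\gamma,1)$, where $\beta<1$, and let $c_m$ be constants. If $u_m+c_m$ converges almost everywhere to a finite function $u$, then $e^u$ is a $2$-quasiconformal Jacobian.
\end{coro}

\begin{proof}
The sum $u_m$ is located in a ball $B(0,R_m)$, and we may take $R_m\to\infty$. Proposition~\ref{small} gives mappings with Jacobians $e^{u_m-\sigma_m}$, where $|\sigma_m(x)-\sigma_m(0)|\le(|x|/R_m)^{1/2}$. Compose them with similarities so that they fix $0$ and have Jacobians $\exp(u_m+c_m-\sigma_m+\sigma_m(0))$. Now apply Lemma~\ref{limit}.
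\end{proof}

\subsection{Merging dyadic pieces}
\label{merging-section}

For a dyadic cube $Q$ let $\ell(Q)$ be its side and $x_Q$ its center. For $u\in W^{1,1}_{loc}(\R^n)$ and $\ell=\ell(Q)$ put
$$
h_Q=(\chi_Q*\varphi_\ell)\cdot\left(u*\varphi_{\ell/2}-u*\varphi_\ell\right),\qquad
b_Q=\ell^{1-n}\int_{5Q}|\nabla u| .
$$
The function $h_Q$ vanishes outside $3Q$. By the Poincar\'e inequality,
\begin{equation}\label{piece}
|h_Q|+\ell(Q)\,|\nabla h_Q|\lesssim b_Q .
\end{equation}
The sum of $h_Q$ over all cubes of side $\ell$ is $u*\varphi_{\ell/2}-u*\varphi_\ell$.

Let $\mathcal F_m$ be the finite family of dyadic cubes $Q\subset B(0,4^m)$ with $2^{-m}<\ell(Q)\le2^m$. If the numbers $b_Q$ are bounded, then $\nabla(u*\varphi_\ell)\to0$ uniformly as $\ell\to\infty$. Hence, with $c_m=u*\varphi_{2^m}(0)$,
\begin{equation}\label{expansion}
u=\lim_{m\to\infty}\Big(c_m+\sum_{Q\in\mathcal F_m}h_Q\Big)\quad\text{almost everywhere.}
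\end{equation}

\begin{lemm}\label{merging}
Let $q\ge1$, $0<\alpha<\beta<1$ and $\gamma=(\beta-\alpha)/q$. Let $\mathcal F$ be a finite family of dyadic cubes lying in a ball $D$. Suppose that for every dyadic cube $R$
$$
m(R):=\sum_{Q\in\mathcal F,\ Q\subset R}b_Q^q\,\ell(Q)^\alpha\le a^q\,\ell(R)^\alpha .
$$
Then $\sum_{Q\in\mathcal F}h_Q$ is a $(\beta,\gamma)$-sparse sum of size $Ca$ located in $C_0D$. Here $C=C(n,q,\alpha,\beta)$ and $C_0=C_0(n)$.
\end{lemm}

\begin{proof}
We use the usual stopping time construction. Put $d(R)=m(R)/\ell(R)^\beta$. Discard the cubes of $\mathcal F$ with $b_Q=0$. Call \emph{roots} the dyadic cubes with side in $(2r(D),4r(D)]$ that contain a cube of $\mathcal F$; there are at most $2^n$ of them. The roots are declared \emph{principal}. If $R$ is principal, then the maximal dyadic cubes $Q\subset R$ with $d(Q)>2d(R)$ are also principal, and we call them the children of $R$. There are finitely many principal cubes, since each of them contains a cube of $\mathcal F$ and lies in a root.

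Assign each $Q\in\mathcal F$ to the smallest principal cube $R$ containing it, and let $g_R$ be the sum of the $h_Q$ assigned to $R$. For such $Q$ we have $d(Q)\le2d(R)\le2a^q\ell(R)^{\alpha-\beta}$. Therefore
$$
b_Q^q\le d(Q)\,\ell(Q)^{\beta-\alpha}\le2a^q\left(\ell(Q)/\ell(R)\right)^{\gamma q}.
$$
By~(\ref{piece}), summing over dyadic $\ell$,
$$
|g_R(x)-g_R(y)|\lesssim a\sum_\ell\left(\frac{\ell}{\ell(R)}\right)^\gamma\min\left(1,\frac{|x-y|}\ell\right)\lesssim a\left(\frac{|x-y|}{\ell(R)}\right)^\gamma .
$$
So $\|g_R\|_{B_R}\lesssim a$, where $B_R=B(x_R,2\sqrt n\,\ell(R))$. These balls lie in $C_0D$.

Let $R_0$ be a dyadic cube contained in a root, and let $R$ be the smallest principal cube containing $R_0$. Then $d(R_0)\le2d(R)$. The children $Q$ of $R$ that lie in $R_0$ are disjoint, so
$$
\sum\ell(Q)^\beta\le\frac{m(R_0)}{2d(R)}\le\ell(R_0)^\beta .
$$
If $R_0=R$, the middle term equals $\ell(R)^\beta/2$. Summing a geometric series over the generations, we find that the sum of $\ell(Q)^\beta$ over all principal $Q\subset R_0$ is at most $3\ell(R_0)^\beta$. Finally, for any ball $B$, the principal cubes lying in $B$ are contained in boundedly many such cubes $R_0$ with $\ell(R_0)\lesssim r(B)$.
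\end{proof}

\begin{coro}\label{light}
Let $\mathcal F$ be a finite family of dyadic cubes in a ball $D$. Suppose that $b_Q\le\eta$ for all $Q\in\mathcal F$, and that the sum of $b_Q^q$ over the cubes of $\mathcal F$ of any one side length is at most $E$. Then $\sum_{\mathcal F}h_Q$ is a $(\frac12,\frac1{4q+4})$-sparse sum of size $C(n,q)(\eta E)^{1/(q+1)}$ located in $C_0D$.
\end{coro}

\begin{proof}
The sum of $b_Q^{q+1}$ over the cubes of one side length is at most $\eta E$. Apply Lemma~\ref{merging} with the exponent $q+1$, $\alpha=1/4$ and $\beta=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{morrey}]
Form $h_Q$ and $b_Q$ for the function $nu$. By H\"older's inequality, $b_Q^p\lesssim\ell(Q)^{p-n}\int_{5Q}|\nabla u|^p$. So for a dyadic cube $R$ and $\ell\le\ell(R)$,
$$
\sum_{Q\subset R,\ \ell(Q)=\ell}b_Q^p\lesssim\varepsilon_0^p\left(\ell(R)/\ell\right)^{n-p}.
$$
Choose $\alpha$ and $\beta$ with $n-p<\alpha<\beta<1$. Lemma~\ref{merging} applies to $\mathcal F_m$ with $q=p$ and $a=C\varepsilon_0$. For small $\varepsilon_0$ the theorem follows from~(\ref{expansion}) and Corollary~\ref{small-global}.
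\end{proof}

\subsection{Removing the smallness assumption}
\label{large-section}

\begin{prop}\label{large}
Let $u\in W^{1,1}_{loc}(\R^n)$, and let $e^udx$ be $\Lambda$-doubling. Suppose that for some $q\ge1$ and some positive measure $\lambda$ with $\lambda(\R^n)\le E$,
\begin{equation}\label{control}
b_Q^q\le\int\left(1+\frac{|y-x_Q|}{\ell(Q)}\right)^{-n-1}d\lambda(y)
\end{equation}
for all dyadic cubes $Q$. Then $e^u$ is a $K$-quasiconformal Jacobian with $K=K(n,q,E,\Lambda)$.
\end{prop}

\begin{proof}
{\bf Step 1.} By~(\ref{control}), the sum of $b_Q^q$ over the cubes of one side length is $\lesssim E$. Call $Q$ \emph{light} if $b_Q\le\eta$, and \emph{heavy} otherwise. By Corollary~\ref{light} we can choose $\eta=\eta(n,q,E)$ so that every finite sum of $h_Q$ over light cubes is a sparse sum small enough for Corollary~\ref{small-global}.

\smallskip\noindent{\bf Step 2.} We locate the heavy cubes. Choose $T\ge1$ with $T^{-n-1}E\le\eta^q/2$. For a heavy $Q$, the ball $B_Q=B(x_Q,T\ell(Q))$ has $\lambda(B_Q)\ge\eta^q/2$ by~(\ref{control}).

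Given finitely many of these balls, select a smallest one, discard all the balls that meet it, and repeat. The selected balls are disjoint, so there are at most $2E/\eta^q$ of them. The double of each of the given balls contains the center of a selected one. Now exhaust the heavy cubes by finite families, and pass to a limit of the selected centers in the one-point compactification of $\R^n$. Omitting the point at infinity and adding a point if necessary, we get a nonempty set $Z$ of at most $1+2E/\eta^q$ points which meets the closure of every $2B_Q$.

Let $\delta(x)=\dist(x,Z)$. If $Q$ is heavy and $x\in3Q$, then $\ell(Q)\gtrsim\delta(x)$. By~(\ref{piece}),
$$
\sum_{Q\text{ heavy}}|\nabla h_Q(x)|\lesssim\sum_{\ell\gtrsim\delta(x)}\frac1\ell\lesssim\frac1{\delta(x)} .
$$
Fix $x_0\notin Z$. The series $u_2=\sum_{Q\text{ heavy}}(h_Q-h_Q(x_0))$ converges locally uniformly in the connected set $\R^n\setminus Z$, and $|\nabla u_2|\lesssim1/\delta$. So $u_2$ is regular in $\R^n\setminus Z$ with controlled constants.

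\smallskip\noindent{\bf Step 3.} By~(\ref{expansion}), the function $u_1=u-u_2$ is almost everywhere a limit of finite sums over light cubes plus constants. By Corollary~\ref{small-global}, $e^{u_1}=J_{f_1}$ for a $2$-quasiconformal $f_1$. The measure with density $\exp(u_2\circ f_1^{-1})$ is the image of $e^udx$ under $f_1$. By Lemma~\ref{transfer} it is doubling, and $u_2\circ f_1^{-1}$ is regular outside $f_1(Z)$. By Lemma~\ref{finite} this density is the Jacobian of a quasiconformal $f_2$ with a controlled constant. Then $J_{f_2\circ f_1}=e^{u_2}e^{u_1}=e^u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sobolev}]
We apply Proposition~\ref{large} to $nu$. Since $b_Q^n\lesssim\int_{5Q}|\nabla u|^n$, condition~(\ref{control}) holds with $q=n$ and $\lambda=C|\nabla u|^ndx$.

By Trudinger's inequality~\cite{Tr}, the mean value of $\exp(n|u-u_{2B}|)$ over $2B$ is bounded in terms of $n$ and $E$. In particular $|u_B-u_{2B}|\lesssim1$. Together with Jensen's inequality this gives
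$$
\int_{2B}e^{nu}\lesssim|B|\,e^{nu_{2B}}\lesssim|B|\,e^{nu_B}\le\int_Be^{nu}.
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{potential}]
We have $|\nabla u(x)|\le\int|x-y|^{-1}d|\nu|(y)$. So for the function $nu$,
$$
b_Q\lesssim\int\left(1+|y-x_Q|/\ell(Q)\right)^{-1}d|\nu|(y).
$$
By H\"older's inequality, (\ref{control}) holds with $q=n+1$ and $\lambda=CE^n|\nu|$.

It remains to check doubling. Let $B$ be a ball of radius $r$. For $y\notin4B$ the oscillation of $\log|x-y|$ over $x\in2B$ is bounded by an absolute constant. Hence there is a constant $c$ such that for $x\in2B$
$$
u(x)=c+\int_{4B}\log\frac{8r}{|x-y|}\,d\nu(y)+O(E).
$$
The logarithm here is positive, and its mean value over $x\in B$ is bounded. So $u_B\ge c-O(E)$, and $\int_Be^{nu}\gtrsim|B|e^{nc}$ by Jensen's inequality.

Put $b'=\nu^+(4B)\le b$. If $b'=0$, then $e^{nu}\lesssim e^{nc}$ on $2B$. Otherwise Jensen's inequality gives
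$$
e^{nu(x)}\lesssim e^{nc}\int_{4B}\left(\frac{8r}{|x-y|}\right)^{nb'}\frac{d\nu^+(y)}{b'} .
$$
Since $nb'\le nb<n$, in both cases $\int_{2B}e^{nu}\lesssim|B|e^{nc}$. So Proposition~\ref{large} applies to $nu$.
\end{proof}

\subsection{The boundary value problem}
\label{boundary-section}

\begin{proof}[Proof of Theorem~\ref{dirichlet}]
The function $u=\log\rho$ is bounded and belongs to $W^{1,n}(\Omega)$. Take a Whitney cover whose parameter $\kappa=\kappa(n)$ is so small that $2C_0M\kappa\le1/2$. The balls $2C_0MD_S$ lie in $\Omega$ and have overlap at most $A=A(n)$. Let $u^S=\theta_S\cdot(u-u_{D_S})$. By the Poincar\'e inequality, $\int|\nabla u^S|^n\lesssim\int_\Omega|\nabla u|^n$.

\smallskip\noindent{\bf Step 1.} For a small $\tau>0$ let $\ell_S$ be the power of $2$ in $(\tau r_S/2,\tau r_S]$. Form the pieces $h_Q$ of the function $u^S$. Almost everywhere
$$
u^S-u^S*\varphi_{\ell_S}=\sum_{\ell(Q)\le\ell_S}h_Q ,
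$$
and the cubes with $h_Q\ne0$ in this sum lie in $2D_S$. For these cubes
$$
b_Q^n\lesssim\int_{5Q}|\nabla u^S|^n\lesssim\int_{5Q\cap\Omega}|\nabla u|^n+\tau^n\sup|u|^n .
$$
The right side tends to $0$ as $\tau\to0$, uniformly in $S$ and $Q$, because $\Omega$ is bounded. The sum of $b_Q^n$ over the cubes of one side length is $\lesssim\int_\Omega|\nabla u|^n$. By Corollary~\ref{light} we can fix $\tau$ so that all the partial sums are sparse sums located in $2C_0D_S$, small enough for Proposition~\ref{small} with overlap $A$.

Let $u_1=\sum_S(u^S-u^S*\varphi_{\ell_S})$ and
$$
u_2=u-u_1=\sum_S\theta_S\,u_{D_S}+\sum_Su^S*\varphi_{\ell_S}.
$$
The function $u_2$ is bounded, and so is $\delta|\nabla u_2|$.

\smallskip\noindent{\bf Step 2.} Apply Proposition~\ref{small} to finitely many $S$ and to partial sums. The error $\sum\sigma^S$ is bounded by $A$ and is $(1/2,C)$-regular in $\Omega$. We pass to the limit by the Arzel\`a--Ascoli theorem and Lemma~\ref{limit}. This gives a quasiconformal $f_1$, equal to the identity outside $\Omega$, such that $\log J_{f_1}=u_1-\sigma$ in $\Omega$, where $\sigma$ is bounded and regular in $\Omega$. The function $\log J_{f_1}$ is bounded on $\R^n$, so $f_1$ is biLipschitz.

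\smallskip\noindent{\bf Step 3.} The function $w=(u_2+\sigma)\circ f_1^{-1}$ is bounded, and it is regular in $f_1(\Omega)=\Omega$ by Lemma~\ref{transfer}. Also $\int_\Omega e^w=\int_\Omega e^{u_2+\sigma}J_{f_1}=\int_\Omega\rho=|\Omega|$. Let $f_2$ be the mapping given by Proposition~\ref{whitney} for $w$. Then $f_2\circ f_1$ has the required properties.
\end{proof}

\section{Main lemma}
\label{main-section}

\begin{lemm}\label{main-lemma}
Let $u$ be a $(1,\gamma)$-sparse sum of size $a$ located in a ball $D$, and put $\sigma=u*\varphi_{r(D)}$. Then $\sigma$ vanishes outside $2D$ and $|\sigma|+r(D)|\nabla\sigma|\le Ca$. There is a Lipschitz vector field $v$ vanishing outside $5D$ such that, almost everywhere,
$$
\dv v=u-\sigma,\qquad\left|Dv-\tfrac1n(\dv v)I\right|\le Ca .
$$
The constant $C$ depends only on $n$ and $\gamma$.
\end{lemm}

We first solve the equation for each bump separately. The trace-free parts of the gradients pile up at points covered by many balls. We cancel them there by divergence-free shears, which is possible because such points have short projections on every line.

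\begin{clai}\label{naive}
The estimate for $\sigma$ holds. There is a $C^1$ field $v_0$ vanishing outside $5D$ such that $\dv v_0=u-\sigma$ and the trace-free part of $Dv_0$ is a $(1,\gamma)$-sparse sum of trace-free matrix functions, of size $Ca$, located in $5D$.
\end{clai}

\begin{proof}
Write $u=\sum g_i$, and put $a_i=\|g_i\|_{B_i}$, $r_i=r(B_i)$ and $r=r(D)$. Then $\int|u|\lesssim\sum a_ir_i^n\le ar^n$, which gives the estimate for $\sigma$. By~(\ref{heat}), the field $v_0=\int_0^ru*\psi_t\,dt$ has divergence $u-\sigma$. It is the finite sum of the fields
$$
v_{i,0}=\int_0^{r_i}g_i*\psi_t\,dt,\qquad
v_{i,j}=\int_{2^{j-1}r_i}^{\min(2^jr_i,\,r)}g_i*\psi_t\,dt\quad(j\ge1,\ 2^{j-1}r_i<r).
$$
The field $v_{i,j}$ vanishes outside $2^{j+1}B_i\subset5D$. By~(\ref{mollify}),
$$
|Dv_{i,0}(x)-Dv_{i,0}(y)|\lesssim a_ir_i^{-\gamma}\int_0^{r_i}\min\left(t^{\gamma-1},|x-y|\,t^{\gamma-2}\right)dt\lesssim a_i\left(\frac{|x-y|}{r_i}\right)^\gamma.
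$$
For $j\ge1$ we use $|\nabla^2(g_i*\psi_t)|\lesssim a_ir_i^nt^{-n-2}$. In both cases $\|Dv_{i,j}\|_{2^{j+1}B_i}\lesssim2^{-jn}a_i$. Since $n\ge2$, for every ball $B$
$$
\sum_{2^{j+1}B_i\subset B}2^{-jn}a_i\cdot2^{j+1}r_i\lesssim\sum_{B_i\subset B}a_ir_i\le a\,r(B).
$$
\end{proof}

For the next four claims let $\sum P_k$ be a $(1,\gamma)$-sparse sum of size $1$ of trace-free matrix functions. Denote its balls by $B_k$, and put $r_k=r(B_k)$ and $a_k=\|P_k\|_{B_k}$. Let $H\ge1$ be a constant depending only on $n$ and $\gamma$, to be chosen in Claim~\ref{approximate}. Define
$$
t(x)=\inf\Big\{t>0:\ \sum_{k:\,r_k\le t}a_k\,\chi_{B_k}(x)>H\Big\}\in(0,\infty].
$$

\begin{clai}\label{projection}
Let $G$ be a ball of radius $t$ and $\xi$ a unit vector. There is an open set $F\subset\R$ of length at most $6t/H$ such that $x\cdot\xi\in F$ whenever $x\in G$ and $t(x)<t$.
\end{clai}

\begin{proof}
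The balls $B_k$ with $r_k\le t$ that meet $G$ lie in $3G$, so $\sum a_kr_k\le3t$ over them. Let $I_k$ be the image of $B_k$ under $x\mapsto x\cdot\xi$. The function $\sum a_k\chi_{I_k}$, summed over the same balls, has integral at most $6t$. Take for $F$ the set where it exceeds $H$.
\end{proof}

\begin{clai}\label{approximate}
The constant $H$ can be chosen so that the following holds. Let $P$ be a trace-free matrix function vanishing outside a ball $B$ of radius $r$, with $\|P\|_B<\infty$. Then there are a Lipschitz divergence-free field $w$ and a trace-free matrix function $R$, both vanishing outside $B$, such that $\|R\|_B\le\frac12\|P\|_B$ and, almost everywhere,
$$
|Dw(x)-P(x)-R(x)|\lesssim\|P\|_B\,\min\left(1,t(x)/r\right)^\gamma .
$$
\end{clai}

\begin{proof}
After rescaling we may assume that $r=1$ and $\|P\|_B=1$. Until $H$ is chosen, the implied constants do not depend on it.

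First we split $P$ into smooth pieces supported in $B$. For $m\ge0$ let
$$
P^{(m)}=\left(P\cdot\chi_{(1-2^{-m})B}\right)*\varphi_{2^{-m-1}} ,
$$
so that $P^{(0)}=0$. Outside $(1-2^{-m})B$ we have $|P|\le2^{-m\gamma}$. Together with~(\ref{mollify}) this gives $|P^{(m)}-P|\lesssim2^{-m\gamma}$ and $|\nabla^jP^{(m)}|\lesssim2^{m(j-\gamma)}$ for $j=1,2,3$.

The matrices $\zeta\otimes\xi$, where $\xi$ and $\zeta$ are orthogonal unit vectors, span the space of trace-free matrices. Fix a basis of this form. Expand $P^{(m)}-P^{(m-1)}$ in this basis and multiply by a smooth partition of unity at scale $t=2^{-m}$. This writes $P$ as a sum of terms $p\cdot\zeta\otimes\xi$. In each term $p$ is a smooth function supported in $B\cap G$, where $G$ is a ball of radius $t$, and
$$
|\nabla^jp|\lesssim t^{\gamma-j},\qquad0\le j\le3 .
$$
For each $t$ the balls $G$ have bounded overlap.

Consider one term, and let $F$ be the set given by Claim~\ref{projection} for $G$ and $\xi$. Let $\Psi$ be the function on $\R$ with $\Psi''=\chi_F$ which vanishes, together with $\Psi'$, at the projection of the center of $G$. On the projection of $G$ we have $|\Psi'|\lesssim t/H$ and $|\Psi|\lesssim t^2/H$. Put
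$$
\Phi(x)=p(x)\,\Psi(x\cdot\xi),\qquad w'=(\partial_\xi\Phi)\,\zeta-(\partial_\zeta\Phi)\,\xi .
$$
The field $w'$ is Lipschitz and divergence-free, and
$$
Dw'=p(x)\,\chi_F(x\cdot\xi)\;\zeta\otimes\xi+R' .
$$
Here the entries of $R'$ are linear combinations, with bounded coefficients, of the entries of $\Psi'\nabla p$ and $\Psi\nabla^2p$. Hence
$$
|R'|\lesssim t^\gamma/H,\qquad|\nabla R'|\lesssim t^{\gamma-1}.
$$
The matrix $R'$ is trace-free, because the other two terms of the identity are.

Let $w$ and $R$ be the sums of $w'$ and $R'$ over all the terms. The first series converges in the Lipschitz norm, since $|Dw'|\lesssim t^\gamma$. Summing over dyadic $t$, we get
$$
|R(x)-R(y)|\lesssim\sum_t\min\left(t^\gamma/H,\ t^{\gamma-1}|x-y|\right)\lesssim H^{\gamma-1}|x-y|^\gamma .
$$
We choose $H$ so large that $\|R\|_B\le1/2$.

Finally, $Dw-P-R$ is the sum of the terms $p(x)(\chi_F(x\cdot\xi)-1)\,\zeta\otimes\xi$. By Claim~\ref{projection} such a term vanishes at $x$ if $t>t(x)$. The remaining terms contribute at most $C\sum t^\gamma$, summed over dyadic $t\le\min(1,t(x))$.
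\end{proof}

\begin{clai}\label{exact}
For each $k$ there is a Lipschitz divergence-free field $w_k$ vanishing outside $B_k$ such that, almost everywhere,
$$
|Dw_k(x)-P_k(x)|\lesssim a_k\,\chi_{B_k}(x)\min\left(1,t(x)/r_k\right)^\gamma .
$$
\end{clai}

\begin{proof}
Apply Claim~\ref{approximate} to $P_k$ in the ball $B_k$, then to $-R$ in the same ball, and so on. The norms of the data are at most $a_k,a_k/2,a_k/4,\dots$. So the sum $w_k$ of the resulting fields converges in the Lipschitz norm, and the matrices $R$ cancel in $Dw_k$.
\end{proof}

\begin{clai}\label{summation}
For every $x$ we have $\sum_ka_k\,\chi_{B_k}(x)\min(1,t(x)/r_k)^\gamma\lesssim1$.
\end{clai}

\begin{proof}
By the definition of $t(x)$, the terms with $r_k<t(x)$ add up to at most $H$. If $t(x)=\infty$, there are no other terms. Otherwise let $m\ge0$, and consider the balls $B_k$ containing $x$ with $2^mt(x)\le r_k<2^{m+1}t(x)$. They lie in $B(x,2^{m+2}t(x))$, so $\sum a_k\le4$ over them. Hence the other terms add up to at most $4\sum_{m\ge0}2^{-m\gamma}$.
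\end{proof}

\begin{proof}[Proof of Lemma~\ref{main-lemma}]
Let $v_0$ be the field from Claim~\ref{naive}. Multiplying $u$ by a constant, we may assume that $a\approx1$ and that the trace-free part of $Dv_0$ is a sparse sum $\sum P_k$ of size $1$. Let $w_k$ be the fields from Claim~\ref{exact}, and put $v=v_0-\sum w_k$. This field is Lipschitz, vanishes outside $5D$, and has the same divergence as $v_0$. The trace-free part of $Dv$ is $\sum(P_k-Dw_k)$, which is bounded by Claims~\ref{exact} and~\ref{summation}.
\end{proof}

\section{BiLipschitz parametrization of conformal metrics}
\label{metric-section}

\begin{proof}[Proof of Corollary~\ref{metrics}]
Let $f$ be $K$-quasiconformal with $J_f=e^{nu}$. Then $\|Df\|\le K^{1/n}e^u$ almost everywhere. The least singular value of $Df$ is at least $J_f/\|Df\|^{n-1}\ge K^{-1}e^u$, so $\|Df^{-1}\|\le K\exp(-u\circ f^{-1})$ almost everywhere.

Both $f$ and $f^{-1}$ are Sobolev mappings, and the right sides of these bounds are continuous. Hence both mappings are locally Lipschitz, and the same bounds hold for their pointwise Lipschitz constants at every point. So for every curve $\Gamma$ the ratio of the Euclidean length of $f\circ\Gamma$ to the length of $\Gamma$ in the metric $e^{2u}|dx|^2$ lies between $1/K$ and $K$. The same is then true for distances.

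For a normal metric we apply this with $\nu=c_n^{-1}Q_g\,d\mathrm{vol}_g$ and $b=c_n^{-1}\int Q_g^+\,d\mathrm{vol}_g$. The additive constant in $u$ is absorbed by a homothety.
\end{proof}

\end{document}
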